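# Logarithmic negativity between two regions of the free Fermi gas: the interface law in all dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** Eisler and Zimborás [Phys. Rev. B **93**, 115148 (2016)] conjectured that the logarithmic negativity between two adjacent regions in a free-fermion ground state obeys an area law with a logarithmic enhancement, whose coefficient depends only on the Fermi surface and on the common boundary of the regions. We prove this law in every dimension, in the continuum and on the lattice. It holds for the ordinary, non-Gaussian partial transpose and for its fermionic variant. In one dimension we obtain the Calabrese–Cardy–Tonni formula, up to a bounded error for the former and with its additive constant for the latter. The proof writes the negativity as an average of determinants and controls this average by Schatten quasi-norms. No replica limit is involved.

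---

The entanglement between a region and its complement in a pure state is measured by entropies. For the ground state of the free Fermi gas these grow like $L^{d-1}\ln L$ when the region is dilated by a factor $L$. The coefficient was conjectured by Gioev and Klich [1] and established by Leschke, Sobolev and Spitzer [2]. The idea of [2] is to use Widom's asymptotic formula for smooth functions only, and to control the singular remainder by a Schatten quasi-norm estimate of the same order.

Two regions that do not fill space are in a mixed state, and entropies no longer measure their entanglement. The standard substitute is the *logarithmic negativity* $\mathcal E$, the logarithm of the trace norm of the partially transposed state [3]. For adjacent intervals in a critical chain of central charge $c$, Calabrese, Cardy and Tonni [4] predicted by the replica method that
$$\mathcal E=\frac c4\ln\frac{\ell_1\ell_2}{\ell_1+\ell_2}+\text{const}.$$
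Eisler and Zimborás [5] proposed a counterpart for planar fermions with a Fermi surface. They formulated and tested it for the moments of the partial transpose, from which $\mathcal E$ follows by formal continuation.

As far as we know, neither prediction for $\mathcal E$ has been proved for free fermions, even in the XX chain. The partial transpose of a Gaussian fermionic state is a combination of two non-commuting Gaussian operators [6], so $\mathcal E$ is hard to compute even numerically. It has a computable upper bound [7, 8], which up to a constant is the *fermionic negativity* $\mathcal E_{\rm f}$ of [9]. The asymptotics of $\mathcal E_{\rm f}$ have been studied by replica, Fisher–Hartwig and Riemann–Hilbert calculations in one dimension [9–12], and by a heuristic reduction to chains in higher dimensions [10]. Here we adapt the idea of [2] to prove the asymptotics of both quantities.

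***The theorem.*** We set $\hbar=1$ and first describe the setting.

(a) Position space is $\mathbb R^d$ or $\mathbb Z^d$. The ground state is the gauge-invariant quasi-free state of spinless fermions with one-particle density operator $\Pi:=\chi_\Gamma(P)$, where $P$ is the momentum and $\Gamma$ the Fermi sea.

- For $d=1$ we take $\Gamma=[-k_F,k_F]$ with $k_F>0$, and $k_F<\pi$ on the lattice.
- On $\mathbb R^d$, $d\ge2$, we assume that $\Gamma$ is *admissible*, that is, a bounded Lipschitz domain with piecewise $C^3$ boundary in the sense of [13].
- On $\mathbb Z^d$, $d\ge2$, the sea is a non-empty, non-dense open subset of the torus $\mathbb R^d/2\pi\mathbb Z^d$. Up to a null set it is a disjoint union of finitely many admissible *cells* of diameter at most 1. Outside a closed *singular set* of zero area, $\partial\Gamma$ is a $C^3$ surface with $\Gamma$ on one side. This covers the seas in [5], including the half-filled square lattice.

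(b) The regions $A,B\subset\mathbb R^d$ are bounded and disjoint. We put $C:=\mathbb R^d\setminus(A\cup B)$ and call $\Sigma:=\partial A\cap\partial B$ the *interface*.

For $d\ge2$, each of $A,B$ is a Lipschitz domain with piecewise $C^1$ boundary, to which boundary points may be added. Nothing is assumed about how the two meet. Let $\sigma,\tau$ be the area measures and $m,n$ the unit normals on $\partial\Gamma$ and on $\partial A\cup\partial B$. On the latter set we define the measure
$$J(S):=(2\pi)^{1-d}\int_{\partial\Gamma\times S}d\sigma(p)\,d\tau(x)\,|m(p)\cdot n(x)| .$$
This is unambiguous. Wherever $\partial A$ and $\partial B$ both have tangent planes at a point of $\Sigma$, disjointness forces their exterior normals to be opposite.

For $d=1$, the regions are finite unions of intervals $[x,x')$. Let $x_1<\dots<x_r$ be the points of $\partial A\cup\partial B$, and let $\nu_j^A,\nu_j^B\in\{0,\pm1\}$ be the jumps of $\chi_A,\chi_B$ at $x_j$. On $\mathbb Z$ we take the $x_j$ and $L$ to be integers.

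(c) Let $\rho$ be the ground state reduced to $LA\cup LB$. It acts on the product $\mathcal F_A\otimes\mathcal F_B$ of the two Fock spaces, identified with the Fock space of the union by $\xi\otimes\eta\mapsto\xi\wedge\eta$. The number operators are $N_A,N_B$. Let $\rho^{\sf t}$ be the transpose of $\rho$ in the second factor, in an occupation-number basis. Split it as $\rho^{\sf t}_++\rho^{\sf t}_-$, where $\rho^{\sf t}_+$ commutes and $\rho^{\sf t}_-$ anticommutes with $(-1)^{N_B}$. The ordinary and the fermionic negativity are
$$\mathcal E:=\ln\|\rho^{\sf t}\|_1,\qquad \mathcal E_{\rm f}:=\ln\|\rho^{\sf t}_++i\rho^{\sf t}_-\|_1 .$$

**Theorem.** *Both negativities are finite, and $|\mathcal E-\mathcal E_{\rm f}|\le\frac12\ln2$. As $L\to\infty$, the following holds.*

*If $d\ge2$, then*
$$\mathcal E=\tfrac18\,J(\Sigma)\,L^{d-1}\ln L+o(L^{d-1}\ln L),\tag{1}$$
*and for every even $n\geq2$*
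$$\ln\frac{\operatorname{Tr}(\rho^{\sf t})^n}{\operatorname{Tr}\rho^n}=-\frac1{24}\Big(n-\frac4n\Big)J(\Sigma)\,L^{d-1}\ln L+o(L^{d-1}\ln L).\tag{2}$$

*If $d=1$, then*
$$\mathcal E_{\rm f}=\frac14\sum_{j\ne k}\nu_j^A\nu_k^B\ln\big(\kappa L|x_j-x_k|\big)+|\Sigma|\,c_*+o(1),\tag{3}$$
*and hence $\mathcal E=\frac14|\Sigma|\ln L+O(1)$. Here $|\Sigma|$ is the number of contact points, $\kappa=2k_F$ on $\mathbb R$, $\kappa=2\sin k_F$ on $\mathbb Z$, and, with Barnes' function $G$,*
$$c_*:=\int_{\mathbb R}\frac{ds}{\pi\cosh s}\,\ln|G(1+is/\pi)|^2\approx0.30 .$$

Three comments relate the theorem to earlier work.

(i) For $d=2$ the geometric factor of [5] equals $J(\Sigma)/2$. Formula (2) is the conjecture of [5] for even moments, and (1) is its formal continuation to $n=1$. The number $1/8$ is also the coefficient of the Rényi entropy of order $1/2$ in [2], which is the negativity of a pure bipartition. In (1) the state is mixed, and the boundaries between $A\cup B$ and $C$ drop out.

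(ii) For adjacent intervals of lengths $\ell_1,\ell_2$ proportional to $L$, formula (3) reads
$$\mathcal E_{\rm f}=\frac14\ln\frac{\kappa\,\ell_1\ell_2}{\ell_1+\ell_2}+c_*+o(1).$$
By the Jordan–Wigner transformation, $\mathcal E$ is then the negativity between adjacent spin blocks of the XX chain. So the prediction of [4] holds there with $c=1$, up to a bounded error. For two separated intervals, (3) gives $\mathcal E_{\rm f}\to\frac14\ln\frac{(x_3-x_1)(x_4-x_2)}{(x_3-x_2)(x_4-x_1)}$.

(iii) Two copies of the critical transverse-field Ising chain form one half-filled hopping chain with two sites per spin [14]. The quantity $\mathcal E_{\rm f}$ is additive and invariant under local Bogoliubov transformations [15], and our proof of $|\mathcal E-\mathcal E_{\rm f}|\le\frac12\ln2$ applies to any state. Adjacent Ising blocks therefore have $\mathcal E=\frac18\ln L+O(1)$, as predicted for $c=1/2$.

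***Proof of the theorem.*** We first express $\mathcal E_{\rm f}$ as an average over a real parameter $s$ of logarithms of determinants. For fixed $s$ these have Widom-type asymptotics. The singularity of the absolute value in the trace norm sits at $s=\pm\infty$, and there we use quasi-norms as in [2].

We write $\|\cdot\|_q$ for the Schatten (quasi-)norms and recall that $\|\cdot\|_q^q$ is subadditive for $0<q\le1$ [16]. Constants implied by $\lesssim$ do not depend on $L\ge2$ or on $s$. Let $f_L$ denote multiplication by $f(x/L)$, and let $\Pi^\perp:=1-\Pi$. On the range of $\Pi$ put
$$T(f):=\Pi f_L\Pi,\qquad T_X:=T(\chi_X),$$
so that $T_A+T_B+T_C=1$. We also use
$$Z^{(z)}:=z\chi_A-z^{-1}\chi_B+\chi_C,\qquad Z_s:=Z^{(ie^s)}=ie^{s}\chi_A+ie^{-s}\chi_B+\chi_C,$$
and the average $\langle F\rangle:=\int_{\mathbb R}F(s)(\pi\cosh s)^{-1}ds$. It satisfies
$$\langle1\rangle=1,\qquad\langle s^2\rangle=\frac{\pi^2}4,\qquad\big\langle\ln|1+ie^s\lambda|\big\rangle=\ln(1+|\lambda|)\quad(\lambda\in\mathbb R).\tag{4}$$

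**Lemma 1 (Negativity as an average of determinants).** *We have $|\mathcal E-\mathcal E_{\rm f}|\le\frac12\ln2$ and*
$$\mathcal E_{\rm f}=\big\langle\ln|\det T(Z_s)|\big\rangle<\infty.\tag{5}$$
*For even $n$, the number $\ln\operatorname{Tr}(\rho^{\sf t})^n$ differs from $\sum_{z^n=-1}\ln|\det T(Z^{(z)})|$ by at most $\frac n2\ln2$.*

The upper bound on $\mathcal E$ is that of [7, 8]. The operator $W$ below is a form of the twisted partial transpose of [11]. Formula (5) is an integral version of Matsuda and Gong's description of $\mathcal E_{\rm f}$ by a twisted characteristic polynomial [17].

*Proof.* Let $u:=(-1)^{N_A}$ and $v:=(-1)^{N_B}$. Let $V$ be the unitary equal to $1$ where $v=1$ and to $i$ where $v=-1$. The map
$$\Phi(S):=\tfrac12(S+vS+Sv-vSv)=\tfrac{1-i}2\,VSV+\tfrac{1+i}2\,V^*SV^*$$
reverses the sign of one of the four blocks of $S$, so $\Phi^2$ is the identity. The second expression shows that $\Phi$ increases any Schatten norm by at most a factor $\sqrt2$. Hence
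$$2^{-1/2}\|S\|_n\le\|\Phi(S)\|_n\le2^{1/2}\|S\|_n\qquad(n\ge1).\tag{6}$$
Since $V\Phi(\rho^{\sf t})V=\rho^{\sf t}_++i\rho^{\sf t}_-$, this compares $\mathcal E$ with $\mathcal E_{\rm f}$.

Let $D$ be the compression of $\Pi$ to $\mathfrak h_A\oplus\mathfrak h_B$, the one-particle space of $LA\cup LB$. It is of trace class. Neither $0$ nor $1$ is an eigenvalue, because functions of bounded support have analytic Fourier transforms. Thus $\rho=\det(1-D)\,\mathcal F(H)$, where $H:=D(1-D)^{-1}>0$ and $\mathcal F(H):=\bigoplus_k\wedge^kH$. Put $S:=\mathcal F(H)^{\sf t}$ and $W:=\Phi(S)$. Both commute with $N_A-N_B$, hence with $uv$.

Suppose first that $\mathfrak h_A,\mathfrak h_B$ are finite-dimensional. The creation operator of $f\oplus g$ is $a^*(f)+u\,b^*(g)$, where $a^*,b^*$ act on the two tensor factors. The transpose of $b^*(g)=\sum g_jb_j^*$ is $b[g]:=\sum g_jb_j$. If $f'\oplus g'=H(f\oplus g)$, then
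$$\mathcal F(H)\big(a^*(f)+u\,b^*(g)\big)=\big(a^*(f')+u\,b^*(g')\big)\mathcal F(H).$$
Partial transposition gives
$$S\,a^*(f)+b[g]\,S\,u=a^*(f')\,S+u\,S\,b[g'].$$
We apply $\Phi$, using $\Phi(b_jS)=b_jWv$ and $\Phi(Sb_j)=vWb_j$. With $\tilde b^*(g):=uv\,b[g]=-b[g]\,uv$, the result is
$$W\big(a^*(f)-\tilde b^*(g')\big)=\big(a^*(f')+\tilde b^*(g)\big)W.\tag{7}$$

The operators $a^*,\tilde b^*$ are again fermionic creation operators, with number operator $\tilde N=N_A-N_B+\dim\mathfrak h_B$. Since the $BB$ block of $H$ is invertible, the rule $f\oplus(-g')\mapsto f'\oplus g$ defines an operator $\tilde H$. It is self-adjoint, because its quadratic form
$$(f,f')-(g',g)=\big(f\oplus g,H(f\oplus g)\big)-2\operatorname{Re}(g,g')$$
is real. As $W$ commutes with $\tilde N$, it multiplies the new vacuum by a number $w$. By (7), $W=w\,\mathcal F(\tilde H)$ in the new Fock structure.

In the occupation-number basis, the diagonal of $W$ is $(-1)^{N_B}$ times that of $\mathcal F(H)$. Computing $\operatorname{Tr}Wz^{\tilde N}$ in two ways gives
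$$w\det(1+z\tilde H)=z^{\dim\mathfrak h_B}\det\big(1+HZ^{(z)}_L\big).$$
Also $\|W\|_n^n=|w|^n\det(1+|\tilde H|^n)$. We use (4) and $\langle s\rangle=0$ for $n=1$, and $\prod_{z^n=-1}(1+z\lambda)=1+\lambda^n$ for even $n$. This yields
$$\ln\|W\|_1=\big\langle\ln|\det(1+HZ_{s,L})|\big\rangle,\qquad\|W\|_n^n=\prod_{z^n=-1}\big|\det\big(1+HZ_L^{(z)}\big)\big|.\tag{8}$$

In infinite dimensions, compress $H$ to the first $k$ basis vectors of $\mathfrak h_A$ and of $\mathfrak h_B$, and call the result $H_k$. The corresponding $W_k$ are compressions of $W$ to subspaces increasing to the whole space, so $\|W_k\|_n\to\|W\|_n$. The determinants converge because $H_k\to H$ in trace norm. On $\mathfrak h_A\oplus\mathfrak h_B$ we have $0\le -iZ_{s,L}\le e^{|s|}$, so the min–max principle gives
$$0\le\ln|\det(1+H_kZ_{s,L})|\le\tfrac12\operatorname{Tr}\ln(1+e^{2|s|}H^2).$$
By (4) the right side has average at most $2\operatorname{Tr}H$. Hence (8) persists by dominated convergence. Finally, $\det(1-D)\det(1+HZ_L)=\det\big(1+D(Z_L-1)\big)=\det T(Z)$ for $Z=Z^{(z)}$. ∎

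We remove the volume term by defining
$$R_L(Z):=\ln|\det T(Z)|-\operatorname{Tr}T(\ln|Z|).$$
For $Z=Z_s$ the subtracted term is $s\operatorname{Tr}(T_A-T_B)$, which is odd in $s$. Therefore
$$\mathcal E_{\rm f}=\langle R_L(Z_s)\rangle.\tag{9}$$

Two elementary facts will be used repeatedly. First, let $M,M'$ be trace-class perturbations of the identity whose inverses have norm at most $K$. Then
$$\big|\ln|\det M|-\ln|\det M'|\big|\le q^{-1}K^q\,\|M-M'\|_q^q\qquad(0<q\le1).\tag{10}$$
Indeed, $\ln|\det(1+N)|\le\operatorname{Tr}\ln(1+|N|)\le q^{-1}\|N\|_q^q$, and we apply this to $M'^{-1}M$ and to $M^{-1}M'$. Second, $\operatorname{Re}(e^{-i\pi/4}Z_s)\ge e^{-|s|}/\sqrt2$. So every compression of multiplication by $Z_s$ is invertible, with inverse of norm at most $\sqrt2\,e^{|s|}$.

Now let $d\ge2$ and $\omega_L:=L^{d-1}\ln L$. The next lemma collects the semiclassical input. In the continuum, its first three statements are due to Sobolev.

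**Lemma 2 (Quasi-norm bound and local Widom formula).** *Let $X\in\{A,B\}$. Let $\phi$ be smooth, real, and constant outside a bounded set, and let $g$ be a polynomial with $g(0)=g(1)=0$. Then*
$$\|[\Pi,\chi_{LX}]\|_q^q\lesssim\omega_L\qquad(0<q\le2),\tag{11}$$
$$\|[\Pi,\phi_L]\|_1\lesssim L^{d-1},\tag{12}$$
$$\operatorname{Tr}T(\phi)g(T_X)=I(g)\,\omega_L\int_{\partial X}\phi\,dJ+o(\omega_L),\qquad I(g):=\frac1{4\pi^2}\int_0^1\frac{g(t)\,dt}{t(1-t)}.\tag{13}$$
*If $0\le\phi\le1$ has compact support in an open set $U$, then*
$$\limsup_{L\to\infty}\omega_L^{-1}\|[\Pi,(\phi\chi_C)_L]\|_2^2\le c_\Gamma\,\tau\big(U\cap(\partial A\cup\partial B)\setminus\Sigma\big),\tag{14}$$
*where $c_\Gamma$ depends only on $\Gamma$.*

*Proof.* We treat $\mathbb R^d$ here and the lattice in the Appendix. Put $D_X:=\chi_{LX}\Pi\chi_{LX}$. By [18, Corollary 4.7], as used in [2], we have $\operatorname{Tr}[D_X(1-D_X)]^\gamma\lesssim\omega_L$ for $0<\gamma\le1$. For $\gamma=q/2$ this is (11).

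Let $b:=\phi_L\theta(P)$ with $\phi,\theta\in C_c^\infty(\mathbb R^d)$. Theorem 4.1 and Lemmas 3.6 and 3.7 of [13], combined by a partition of unity, state that
$$\|[b,\Pi]\|_1+\|[b,\chi_{LX}]\|_1\lesssim L^{d-1}$$
and
$$\operatorname{Tr}b\,g(D_X)=\frac{I(g)\,\omega_L}{(2\pi)^{d-1}}\int_{\partial\Gamma\times\partial X}\theta(p)\phi(x)\,|m\cdot n|\,d\sigma\,d\tau+o(\omega_L).\tag{15}$$
By cyclicity and the commutator bound, the left side of (15) may be replaced by $\operatorname{Tr}T(\phi)\theta(P)g(T_X)$. Taking $\theta=1$ on $\Gamma$ gives (13). It also gives (12), because $\Pi^\perp\phi_L\Pi=[b,\Pi]\Pi$. Constants may be added to $\phi$: by (12), changing $\phi$ away from $\overline X$ changes these traces by $O(L^{d-1})$.

For (14), let $k(x-y)$ be the kernel of $\Pi$. Plancherel's identity gives
$$\int|k(y)|^2|e^{ih\cdot y}-1|^2dy=(2\pi)^{-d}|\Gamma\triangle(\Gamma+h)|\lesssim|h|.$$
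Averaging over $|h|\le1/R$ gives $\int_{|y|>R}|k|^2\lesssim1/R$. Hence $\int_{|y|<R}|y||k|^2\lesssim\ln R$ for $R\ge2$. Now
$$\|\phi_L[\Pi,\chi_{LC}]\|_2^2=L^d\int dy\,|k(y)|^2\int dx\,\phi(x)^2\,|\chi_C(x+y/L)-\chi_C(x)|.$$
The normals of $A$ and $B$ cancel on $\Sigma$, so the variation measure $|\nabla\chi_C|$ is $\tau$ restricted to $(\partial A\cup\partial B)\setminus\Sigma$. Fix $0<\delta<\operatorname{dist}(\operatorname{supp}\phi,\partial U)$. For $|y|\le\delta L$ the inner integral is at most $L^{-1}|y|\,|\nabla\chi_C|(U)$. The range $|y|>\delta L$ contributes $O(L^{d-1})$. Together with (12) this proves (14). ∎

The operators $T_A$ and $T_B$ do not commute, so $\det T(Z)$ is not a spectral function of either. The following lemma separates the three kinds of boundary.

**Lemma 3 (Widom formula for three regions).** *Let $Z=z_A\chi_A+z_B\chi_B+\chi_C$, where $z_A,z_B,1$ lie in an open half-plane bounded by a line through $0$. With the logarithm on that half-plane normalized by $\ln1=0$,*
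$$\lim_{L\to\infty}\frac{R_L(Z)}{\omega_L}=\frac1{8\pi^2}\operatorname{Re}\Big[(\ln z_A-\ln z_B)^2J(\Sigma)+(\ln z_A)^2J(\partial A\setminus\Sigma)+(\ln z_B)^2J(\partial B\setminus\Sigma)\Big].\tag{16}$$

*Proof.* Let $f$ take constant values $f_A,f_B,f_C$ on the three regions, and put
$$\Delta_k(f):=T(f)^k-T(f^k)=\sum_{X_1,\dots,X_k}\big(f_{X_1}\cdots f_{X_k}-f_{X_1}^k\big)\,T_{X_1}\cdots T_{X_k},\tag{17}$$
where each $X_i$ runs over $A,B,C$. Only words with at least two different letters contribute.

If such a word contains the letter $X$, it has a factor $T_XT_Y$ or $T_YT_X$ with $Y\ne X$, and
$$T_XT_Y=\Pi[\Pi,\chi_{LX}][\Pi,\chi_{LY}]\Pi.$$
Multiply the word by $T(\phi)$ and move $\phi_L$ along it to the commutator $[\Pi,\chi_{LX}]$. By (12) this costs $O(L^{d-1})$ in trace norm. Since (11) also holds for $C$, we obtain
$$\|T(\phi)T_{X_1}\cdots T_{X_k}\|_1\le c\,\omega_L^{1/2}\,\|[\Pi,(\phi\chi_X)_L]\|_2+O(L^{d-1}),\tag{18}$$
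with $c$ independent of $\phi$.

Given $\epsilon>0$, choose an open $U\supset\Sigma$ for which the area in (14) is below $\epsilon$. Since $\overline A\cap\overline B=\Sigma$, there is a smooth partition of unity $1=\psi+\psi_A+\psi_B$, constant outside a bounded set, such that

- $\psi\in C_c^\infty(U)$ equals $1$ on $\Sigma$;
- $\psi_A$ vanishes on $\overline B$, and $\psi_B$ vanishes on $\overline A$.

Changing the value $f_X$ affects only those words in (17) that contain $X$. By (18) and (14), we may therefore replace $f_C$ by $f_B$ in $\operatorname{Tr}T(\psi)\Delta_k(f)$, with an error $O(\sqrt\epsilon)\,\omega_L+o(\omega_L)$. With an error $O(L^{d-1})$, we may replace $f_B$ by $f_C$ in the term with $\psi_A$, and $f_A$ by $f_C$ in the term with $\psi_B$. The three terms become
$$\operatorname{Tr}T(\psi)g_{AB}(T_A),\qquad\operatorname{Tr}T(\psi_A)g_{AC}(T_A),\qquad\operatorname{Tr}T(\psi_B)g_{BC}(T_B),$$
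where $g_{XY}(t):=(tf_X+(1-t)f_Y)^k-tf_X^k-(1-t)f_Y^k$. Applying (13) and letting $\epsilon\downarrow0$, we find
$$\frac{\operatorname{Tr}\Delta_k(f)}{\omega_L}\to I(g_{AB})J(\Sigma)+I(g_{AC})J(\partial A\setminus\Sigma)+I(g_{BC})J(\partial B\setminus\Sigma).\tag{19}$$

By the half-plane assumption there is $z_0$ such that $f:=1-Z/z_0$ has $\varrho:=\sup|f|<1$. Then $R_L(Z)=-\operatorname{Re}\sum_k k^{-1}\operatorname{Tr}\Delta_k(f)$. The identity
$$\Delta_k(f)=-\sum_{j=1}^{k-1}T(f)^{k-1-j}\,\Pi f_L\Pi^\perp f_L^j\Pi$$
and (11) give $\|\Delta_k(f)\|_1\lesssim k\varrho^k\omega_L$, uniformly in $k$. So (19) may be summed over $k$. The summed coefficient for the pair $X,Y$ is $I\big(t\mapsto\ln(1+(e^\lambda-1)t)-\lambda t\big)$, with $\lambda=\ln z_X-\ln z_Y$ and $z_C=1$. It vanishes at $\lambda=0$, and its derivative in $\lambda$ is
$$\frac1{4\pi^2}\int_0^1\frac{(e^\lambda-1)\,dt}{1+(e^\lambda-1)t}=\frac\lambda{4\pi^2}.$$
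It therefore equals $\lambda^2/8\pi^2$. ∎

Formula (2) follows at once. Put $\vartheta_j:=(2j-1)\pi/n$ for $1\le j\le n/2$. In Lemma 1 the roots $e^{\pm i\vartheta_j}$ contribute equally, and for $e^{i\vartheta_j}$ we have $\ln z_A=i\vartheta_j$ and $\ln z_B=i(\pi-\vartheta_j)$. The moment $\operatorname{Tr}\rho^n=\det(D^n+(1-D)^n)$ is the analogous product with $z_A=z_B=e^{\pm i\vartheta_j}$. The set of the $\vartheta_j$ is invariant under $\vartheta\mapsto\pi-\vartheta$, so the outer boundaries cancel in the ratio. What remains is $-(4\pi^2)^{-1}J(\Sigma)\sum_j(2\vartheta_j-\pi)^2$, and the sum equals $\frac{\pi^2}6(n-\frac4n)$.

For $Z=Z_s$, formula (16) becomes
$$\frac{R_L(Z_s)}{\omega_L}\to\frac{s^2}{2\pi^2}\,J(\Sigma)+\frac{s^2-\pi^2/4}{8\pi^2}\,J\big((\partial A\cup\partial B)\setminus\Sigma\big).\tag{20}$$
By (4), the right side has average $J(\Sigma)/8$. To exchange this limit with the average in (9), we compare $\Pi$ with a projection that commutes with the three regions. Let
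$$\Pi_0:=\sum_X\chi_{LX}\Pi\chi_{LX},\qquad\Pi':=\chi_{(1/2,1]}(\Pi_0),$$
and fix $0<q\le1$. Since $\Pi-\Pi_0=\sum_X[\Pi,\chi_{LX}]\chi_{LX}$, estimate (11) gives $\|\Pi-\Pi_0\|_q^q\lesssim\omega_L$. As $\Pi^2=\Pi$, the same bound holds for $\Pi_0-\Pi_0^2$. Moreover $|\Pi_0-\Pi'|\le2(\Pi_0-\Pi_0^2)$. Hence
$$\|\Pi-\Pi'\|_1\le\|\Pi-\Pi'\|_q^q\lesssim\omega_L.\tag{21}$$

Apply (10) to $M=1+\Pi(Z_{s,L}-1)\Pi$ and to the operator $M'$ built in the same way from $\Pi'$. Here $K=\sqrt2e^{|s|}$ and $\|M-M'\|_q^q\lesssim e^{q|s|}\omega_L$. Furthermore $\ln|\det M'|=s(n_A-n_B)$, where $n_A,n_B$ are the finite ranks of $\Pi'\chi_{LA}$ and $\Pi'\chi_{LB}$. By (21), these ranks differ from $\operatorname{Tr}T_A$ and $\operatorname{Tr}T_B$ by $O(\omega_L)$. Consequently
$$|R_L(Z_s)|\lesssim e^{2q|s|}\,\omega_L .$$
This has a finite average if $q<1/2$, which is where quasi-norms are needed. Dominated convergence proves (1).

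It remains to treat $d=1$. Let $Z$ be a step function that equals $1$ outside a bounded set and has non-zero values in the closed first quadrant. Write $\lambda_j=2\pi i\beta_j$ for the jump of $\ln Z$ at $x_j$. Then $|\operatorname{Re}\beta_j|\le\frac14$ and $\sum_j\beta_j=0$. We claim that
$$R_L(Z)=\sum_{j<k}2\operatorname{Re}(\beta_j\beta_k)\ln\big(\kappa L|x_j-x_k|\big)+\sum_j\ln|G(1+\beta_j)G(1-\beta_j)|+o(1),\tag{22}$$
and that, for all large $L$ and all $s$,
$$\Big|R_L(Z_s)+\sum_j\operatorname{Re}(\beta_j^2)\ln L\Big|\lesssim e^{|s|/2}.\tag{23}$$
On the line, asymptotics of type (22) go back to [19], as does the technique of separating the jumps. The additional point is the uniform bound (23). We prove both statements first on the circle, then on the line, then on the lattice.

*The circle.* Let $\Pi_n$ project onto $n$ consecutive Fourier modes, let $\mathsf T_n(Z):=\Pi_nZ\Pi_n$, and place the jumps at angles $\vartheta_j$. With $\kappa L|x_j-x_k|$ replaced by $n|e^{i\vartheta_j}-e^{i\vartheta_k}|$, formula (22) is the Fisher–Hartwig theorem for jumps with $|\operatorname{Re}\beta_j|<\frac12$; see [20, Theorem 1.1].

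For (23), write $Z_s=e^{\mu}\varphi_1\cdots\varphi_r$. Here $\mu$ is the mean of $\ln Z_s$, and $\varphi_j(\vartheta):=e^{-i\beta_j(\vartheta-\vartheta_j-\pi)}$ for $0<\vartheta-\vartheta_j<2\pi$. Since $\operatorname{Re}\varphi_j\ge e^{-|s|}/\sqrt2$, we have $\|\mathsf T_n(\varphi_j)^{-1}\|\le\sqrt2e^{|s|}$. Cauchy's determinant formula gives the classical identity [21]
$$\det\mathsf T_n(\varphi_j)=\prod_{l\ge1}\big(1-\beta_j^2/l^2\big)^{\min(l,n)}.$$
Since $\operatorname{Re}\beta_j^2\le\frac1{16}$, it follows that, uniformly in $n$,
$$\ln|\det\mathsf T_n(\varphi_j)|=-\operatorname{Re}(\beta_j^2)\ln n+O(1+s^4).\tag{24}$$

Put $g:=\varphi_1\cdots\varphi_{j-1}$ and $h:=\varphi_j$. Let $\psi$ be smooth, equal to $1$ near $\vartheta_j$ and to $0$ near the other jumps. Then
$$\mathsf T_n(gh)-\mathsf T_n(g)\mathsf T_n(h)=\Pi_n\Big(g\psi\,\Pi_n^\perp h+g\,[\Pi_n^\perp,\psi]\,h+g\,\Pi_n^\perp(1-\psi)h\Big)\Pi_n .$$
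Each term contains a commutator $[\Pi_n,\eta]$, where $\eta$ is one of the smooth functions $g\psi$, $\psi$, $(1-\psi)h$. The operator $[\Pi_n,e^{il\vartheta}]$ has rank at most $2|l|$ and norm at most $1$. Hence
$$\|[\Pi_n,\eta]\|_q^q\le2\sum_l|l||\hat\eta_l|^q .$$
Every derivative of $\eta$ is $O(e^{(r+1)|s|})$. By induction on $j$,
$$\Big\|\mathsf T_n(e^{-\mu}Z_s)-\prod_j\mathsf T_n(\varphi_j)\Big\|_q\lesssim e^{c|s|},$$
with $c$ independent of $q$ and $n$. For small $q$, (10) and (24) now give (23) with $n$ in place of $L$.

*The line.* Rescale the region $LA\cup LB$ to $\epsilon A\cup\epsilon B$, with $\epsilon$ small, and regard it as a subset of the circle. Put $k_L:=k_FL/\epsilon$ and $n:=\lfloor2k_L\rfloor$. After a gauge transformation, the kernels of the compressions $D$ of $\Pi$ and of $\Pi_n$ differ by
$$\frac{\sin k_Lt}{\pi t}-\frac{\sin(nt/2)}{2\pi\sin(t/2)}=\operatorname{Im}\big[e^{int/2}h(t)\big],\qquad h(t):=\frac{e^{i(k_L-n/2)t}}{\pi t}-\frac1{2\pi\sin(t/2)},$$
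where $t=\vartheta-\vartheta'$. The function $h$ and each of its derivatives are bounded on $[-1,1]$, uniformly in $L$ and $\epsilon$. Smooth kernels have rapidly decreasing singular values. On an interval of length $O(\epsilon)$ the difference therefore has $q$-quasi-norm $O(\epsilon)$, for every $q>0$.

In both models the determinant is $\det(1+D(Z-1))$. The identity $(1+MN)^{-1}=1-M(1+NM)^{-1}N$ bounds the inverse of this operator uniformly in $L$ and $\epsilon$, by $O(e^{2|s|})$ when $Z=Z_s$. With $\epsilon$ fixed and $q$ small, (10) transfers (23) to the line. With $Z$ fixed and $q=1$, letting $L\to\infty$ and then $\epsilon\downarrow0$ gives (22) with $\kappa=2k_F$.

*The lattice.* Shift the sites by $\frac12$ and let both versions of $T(Z)$ act on $L^2(-k_F,k_F)$. Let $z_j$ be the value of $Z$ to the right of $x_j$, with $z_0=1$. Summing geometric series gives
$$T^{\mathbb Z}(Z)-T^{\mathbb R}(Z)=\sum_j(z_j-z_{j-1})\,U_jQU_j^* .$$
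Here $U_j$ is multiplication by $e^{-iLx_jp}$, and $Q$ has the kernel $\frac1{2\pi i}\big(\frac1{2\sin(t/2)}-\frac1t\big)$ with $t=p-p'$. This kernel is smooth because $k_F<\pi$. The volume terms of the two models agree, so (10) transfers (23).

As $L\to\infty$, the operator $U_j^*T^{\mathbb R}(Z)U_j$ converges strongly to
$$T_j:=\Pi\big(z_{j-1}\chi_{(-\infty,0)}+z_j\chi_{(0,\infty)}\big)\Pi .$$
The inverses are uniformly bounded, so they converge strongly too. With $N_j:=(z_j-z_{j-1})T_j^{-1}Q$ we get
$$T^{\mathbb R}(Z)^{-1}T^{\mathbb Z}(Z)=1+\sum_jU_jN_jU_j^*+o(1)$$
in trace norm. For $j\ne k$ we have $U_j^*U_k\to0$ weakly, so $N_jU_j^*U_kN_k\to0$ in trace norm. The ratio of the two determinants therefore tends to $\prod_j\det(1+N_j)$.

The $j$-th factor is a function $\zeta(\lambda_j)$ of the jump alone, and reflection shows that $\zeta$ is even. To identify it, take $Z=e^{\lambda\chi_{[0,1)}}$. Then $\det T^{\mathbb Z}(Z)$ is the $L\times L$ Toeplitz determinant with symbol $e^{\lambda\chi_\Gamma}$. Comparing the Fisher–Hartwig theorem with the result on the line gives
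$$|\zeta(2\pi i\beta)|=(\sin k_F/k_F)^{-\operatorname{Re}\beta^2}.$$
Since $-\sum_j\beta_j^2=2\sum_{j<k}\beta_j\beta_k$, this proves (22) with $\kappa=2\sin k_F$.

By (23) we may now average (22) for $Z=Z_s$. The jumps are $\lambda_j=s(\nu_j^A-\nu_j^B)+\frac{i\pi}2(\nu_j^A+\nu_j^B)$, and (4) gives
$$\big\langle2\operatorname{Re}(\beta_j\beta_k)\big\rangle=\tfrac14\big(\nu_j^A\nu_k^B+\nu_k^A\nu_j^B\big).$$
At a contact point $\beta_j=\pm is/\pi$, so the Barnes term averages to $c_*$. At all other points it has one and the same average, by symmetry. That average is zero, as the case $B=\emptyset$, $\mathcal E_{\rm f}=0$ shows. This proves (3). Finally $\sum_{j\ne k}\nu_j^A\nu_k^B=-\sum_j\nu_j^A\nu_j^B=|\Sigma|$, which gives the statement on $\mathcal E$. ∎

***Concluding remarks.*** To leading order, the negativity between two regions of a free Fermi gas is an integral over their interface. The outer boundaries contribute to the individual determinants in (20), and they disappear only in the average over $s$. The non-Gaussian character of the partial transpose changes the negativity by at most $\frac12\ln2$, whatever the size of the system.

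Two related questions are not settled here. Reference [5] also conjectures a formula for the odd moments of $\rho^{\sf t}$. These are not norms, so (6) does not apply to them. In one dimension, our bounds confine the additive constant for $\mathcal E$ to an interval of length $\ln2$, but we have not shown that $\mathcal E-\mathcal E_{\rm f}$ converges.

**APPENDIX: Proof of Lemma 2 on $\mathbb Z^d$**

Suppose first that $\Gamma$ is admissible and has diameter at most 1. Identify the range of $\Pi$ with $L^2(\Gamma)$, both on $\mathbb Z^d$ and on $\mathbb R^d$. Choose a Schwartz function $\eta$ such that $\int\eta(y)e^{-it\cdot y}dy$ equals $1$ for $|t|\le1$ and $0$ for $|t|\ge2$. Let $f$ be $\phi$ or $\phi\chi_X$, with $\phi\in C_c^\infty$ and $X\in\{A,B,C\}$. Comparing kernels shows that $T^{\mathbb Z}(f)$ is the continuum compression of multiplication by
$$\tilde f(y):=\sum_{x\in\mathbb Z^d}f(x/L)\,\eta(y-x).$$
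By Poisson summation, $\sum_x(y-x)^\alpha\eta(y-x)$ equals $1$ for $\alpha=0$ and vanishes for all other multi-indices. Taylor's formula therefore gives, for every $N$,
$$|\tilde f(y)-f(y/L)|\lesssim\big(1+\operatorname{dist}(y,L\partial A\cup L\partial B)\big)^{-N}.$$
For a unit cube $\square$, the number $\|\Pi\chi_\square\|_q$ is independent of the position of the cube. It is finite for all $q>0$, because the kernel $e^{-ip\cdot x}$ is smooth on the bounded set $\Gamma\times\square$. Summing over cubes, we obtain
$$\|T^{\mathbb Z}(f)-T^{\mathbb R}(f)\|_q^q\lesssim L^{d-1}\qquad(0<q\le1).\tag{25}$$
For real $f$ we have $\|[\Pi,f_L]\|_q^q=2\,\|T(f^2)-T(f)^2\|_{q/2}^{q/2}$. Hence (25) transfers (11), (12) and (14) to the lattice. It also transfers the asymptotics (15) of $\operatorname{Tr}T(\phi)\theta(P)g(T_X)$.

For a general sea, write $\Pi=\sum_j\Pi_j$ as a sum over its cells $\Gamma_j$. Then (11), (12) and (14) follow by summation.

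For (13) we may assume, by (12), that $\phi$ has compact support. Take a finite smooth partition of unity $1=\theta_0+\sum_{i\ge1}\theta_i$ on the torus, with $\theta_0$ supported in a small neighbourhood of the singular set. Each other $\theta_i$ is to be supported in a ball on which $\Gamma$ is empty or coincides with an admissible set $\Gamma_i'$ of diameter at most 1. For $f=\phi$ or $\chi_X$,
$$\|[\theta_i(P),f_L]\|_1\le\sum_{y}|\hat\theta_i(y)|\sum_x\big|f((x+y)/L)-f(x/L)\big|\lesssim L^{d-1}.$$
Moving $\theta_i(P)$ through the product, we may thus replace $\Gamma$ by $\Gamma_i'$ in $\operatorname{Tr}T(\phi)\theta_i(P)g(T_X)$, at a cost $O(L^{d-1})$. The first part of the proof then gives (15) for $\theta_i$, $i\ge1$.

For the remaining term, $g(t)$ is divisible by $t(1-t)$, so (11) gives
$$|\operatorname{Tr}T(\phi)\theta_0(P)g(T_X)|\lesssim\omega_L^{1/2}\,\|\theta_0(P)\Pi\chi_{LX}\Pi^\perp\|_2 .$$
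Since $\Pi^\perp\le\Pi_j^\perp$, the square of the last norm is at most
$$\sum_j\|\theta_0(P)\Pi_j\chi_{LX}\Pi_j^\perp\|_2^2\le c\,\omega_L\sum_j\int_{\partial\Gamma_j}\theta_0^2\,d\sigma+o(\omega_L).$$
Here we used (15) for each cell with $g(t)=t(1-t)$, and $c$ does not depend on $\theta_0$. The integrals tend to zero as the support of $\theta_0$ shrinks to the singular set, and so does $\int_{\partial\Gamma}\theta_0\,d\sigma$. This proves (13). ∎
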